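# The $p$-gradient is the first $L^2$-Betti number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $p$-gradient of an infinite, finitely generated, residually-$p$ group equals its first $L^2$-Betti number. Thus Lück approximation holds modulo $p$, in degree one, along every chain that is cofinal in the pro-$p$ topology. The first $L^2$-Betti number is consequently a profinite invariant of finitely generated linear groups. The same argument shows that $p$-ranks of class groups grow sublinearly in every infinite Hilbert $p$-class field tower. The key estimate resembles Lackenby's method of filtering cochains on an abelian $p$-cover by polynomial degree.

## 1. Introduction

Fix a prime $p$. For a finitely generated group $H$, put
$$d_p(H)=\dim H_1(H;\mathbb F_p),\qquad DH=[H,H]H^p .$$
The iterates $D^mH$ form the derived $p$-series. A *residual chain* in $G$ is a descending sequence of finite-index normal subgroups with trivial intersection.

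The *$p$-gradient* of a finitely generated group $G$ is
$$RG_p(G)=\inf_N\frac{d_p(N)-1}{[G:N]},$$
where $N$ runs over the normal subgroups of $p$-power index. The quotient does not increase as $N$ shrinks. So the infimum is the limit along any *cofinal $p$-chain*, meaning a descending sequence of such subgroups that eventually enters each of them. The derived, lower central and Zassenhaus $p$-series are examples.

### Previous results

Lück [Lü] proved that $b_1(G_i;\mathbb Q)/[G:G_i]\to b_1^{(2)}(G)$ for every residual chain in a finitely presented group. He proved the corresponding statement in all degrees for finite complexes.

It is a long-standing problem whether $\mathbb Q$ can be replaced by $\mathbb F_p$; see Ershov–Lück [EL, Question 1.5] and the survey [K]. To my knowledge, the best general results are the following.

* **One inequality.** Ershov and Lück [EL, Theorem 1.6] proved that every infinite, finitely generated, residually-$p$ group satisfies
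$$b_1^{(2)}(G)\le RG_p(G)\le d_p(G). \tag{1}$$
* **Largeness.** Lackenby [L2] proved that a finitely presented group of positive $p$-gradient is large. This gives no lower bound for $b_1^{(2)}$.
* **Special classes.** Equality is known in particular families, such as groups with an infinite amenable normal subgroup (see [EL, §1.4]) and right-angled Artin groups [AOS].
* **Higher degrees.** Avramidi, Okun and Schreve [AOS] showed that mod $p$ approximation fails in degree two. For suitable right-angled Artin groups it fails along every residual chain.
* **Infinite presentations.** Lück and Osin [LO] showed that rational approximation fails for some finitely generated residually-$p$ groups.

### New results

**Theorem A.** *If $G$ is infinite, finitely generated and residually-$p$, then*
$$RG_p(G)=b_1^{(2)}(G).$$
*Equivalently, $d_p(G_i)/[G:G_i]\to b_1^{(2)}(G)$ along every cofinal $p$-chain.*

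No finite presentation is needed, in contrast with the rational case. Theorem A follows from a more general statement: an arbitrary residual chain satisfies mod $p$ approximation once it is pushed down the derived $p$-series, however slowly.

**Theorem B.** *Let $(G_i)$ be a residual chain in an infinite finitely generated group $G$. Let $m_1\le m_2\le\cdots$ tend to infinity, and put $N_i=D^{m_i}G_i$. Then*
$$\limsup_{i\to\infty}\frac{d_p(N_i)}{[G:N_i]}\le b_1^{(2)}(G).$$
*If $G$ is finitely presented, or residually-$p$, then the limit exists and equals $b_1^{(2)}(G)$.*

The first $L^2$-Betti number was known to be a profinite invariant of finitely presented residually finite groups, and a pro-$p$ invariant of finitely presented residually-$p$ groups [BCR, §3]. Some further classes are treated in [M, §5]. Those proofs rely on rational approximation, which we can now avoid.

**Corollary C.** *Let $G$ and $H$ be finitely generated. Then $b_1^{(2)}(G)=b_1^{(2)}(H)$ in each of the following cases.*

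1. *Both are residually-$p$, and their pro-$p$ completions are isomorphic.*
2. *Each is virtually residually-$p$ for some prime, not necessarily the same, and their profinite completions are isomorphic. This includes the case where both are linear.*

**Corollary D.** *Let $X$ be a finite connected 2-complex, or a closed connected orientable manifold of dimension at most four. Let $X_i$ be the covers given by a chain in $G=\pi_1X$ as in Theorem A, or by a chain $(N_i)$ as in Theorem B. Then, in every degree $j$,*
$$\frac{b_j(X_i;\mathbb F_p)}{\deg(X_i\to X)}\longrightarrow b_j^{(2)}(\widetilde X).$$

There is also an arithmetic application. For a finitely generated pro-$p$ group $P$, let $d(P)$ be the minimal number of generators, and put
$$RG(P)=\inf_{U\text{ open}}\frac{d(U)-1}{[P:U]}.$$
Hajir [H] constructed unramified $p$-towers in which the $p$-rank of the class group grows linearly with the degree. Hajir and Maire [HM] study such towers and discuss the rank gradient of tame Galois groups. We show that linear growth never occurs in the full class field tower.

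**Theorem E.** *Let $K$ be a number field.*

1. *Put $K_0=K$, and let $K_{n+1}$ be the Hilbert $p$-class field of $K_n$. There is a constant $C=C(K,p)$ such that, for $n\ge2$,*
$$\operatorname{rk}_p\mathrm{Cl}(K_n)\le 1+C\,\frac{[K_n:K]}{\log n}.$$
2. *If an infinite pro-$p$ extension of $K$ ramifies at only finitely many places, none above $p$, then its Galois group has rank gradient zero.*
3. *Suppose $K$ is totally imaginary and contains $\mu_p$. Let $S$ be a finite set of finite primes containing those above $p$. The Galois group of the maximal pro-$p$ extension unramified outside $S$ has rank gradient $[K:\mathbb Q]/2$.*

Part 3 would follow from Iwasawa's conjecture $\mu=0$. Here it is unconditional.

I do not prove mod $p$ approximation along every residual chain, that is, with $m_i=0$ in Theorem B. That question remains open.

### The method

Lackenby [L1, §3] studies an elementary abelian $p$-cover through cochains that are polynomial in the coordinates of the deck group. He filters them by degree, which he calls the *level*, and counts the conditions that relators impose at each level. An upper bound for the number of conditions gives his lower bounds for homology.

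We bound the number of conditions from below, by a computation that can be read in terms of this filtration. He observes, after his Lemma 3.13, that a cochain linear in the coordinate of $y$ detects the loop $y^2$, but not $y^p$ for odd $p$. For a prime power $q$, the level that detects $y^q$ is $q-1$. We show that $n$ relators of the form $x_j^q\cdot(\text{commutators})$ impose at least $n/q$ conditions at that level, whatever the commutators are.

Hence torsion of small order in $H_1$ forces the normalized mod $p$ homology to drop in a further cover. The total drop along a tower is finite, so such torsion is eventually negligible. Summands of large order are rare for a different reason: the order of the torsion in covers of a finite complex is at most exponential in the degree.

## 2. Torsion forces a drop in homology

We start with a lemma on polynomial matrices. Perturbing a matrix of maximal rank is a classical device for linear spaces of matrices [F].

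**Lemma 1.** *Let $B(t)$ be an $n\times n$ matrix of homogeneous polynomials of degree $q-1\ge1$ in $t=(t_1,\dots,t_n)$, over an algebraically closed field. Suppose that $B(\mu)\mu\neq0$ for every vector $\mu\ne0$. Then $\operatorname{rank}B(\lambda)\ge n/q$ for some $\lambda\neq0$.*

*Proof.* Let $\rho$ be the maximal rank of a value of $B$, attained at $\lambda$. We have $\rho\geq1$ and $B(0)=0$, so $\lambda\ne0$. Choose $\rho$ rows that are independent at $\lambda$, and let $B'(t)$ be the submatrix they form.

Let $z$ be an indeterminate, and consider the condition
$$B'(\lambda+z\mu)\,\mu=0\quad\text{identically in }z .$$
For $0\le a\le q-1$, the coefficient of $z^a$ consists of $\rho$ homogeneous polynomials of degree $a+1$ in $\mu$. So the condition is a system of $q\rho$ homogeneous equations of positive degree in $n$ unknowns. Suppose $q\rho<n$. Then it has a solution $\mu\neq0$.

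All minors of $B(t)$ of size $\rho+1$ vanish identically, so $B(\lambda+z\mu)$ has rank at most $\rho$ over the field of rational functions in $z$. The rows of $B'(\lambda+z\mu)$ are independent, since they are independent at $z=0$. They therefore span the row space, and
$$B(\lambda+z\mu)\,\mu=0.$$
The coefficient of $z^{q-1}$ gives $B(\mu)\mu=0$, a contradiction. ∎

In the rest of this section all groups are pro-$p$, subgroups are closed, and cocycles are continuous.

**Proposition 2.** *Let $H$ be a finitely generated pro-$p$ group. Suppose $H^{ab}=A\oplus A'$ with $A\cong(\mathbb Z/q)^n$, where $q>1$ is a power of $p$. Let $N$ be the kernel of the projection $H\to A$. Then*
$$\frac{d(N)-1}{[H:N]}\le d(H)-1-\frac n{q^2}.$$

*Proof.* We may assume $n\ge1$. Put $d=d(H)$. Choose generators $x_1,\dots,x_d$ such that the first $n$ map to a basis of $A$ and the others map into $A'$. Let $F$ be the free pro-$p$ group on these symbols. For $j\le n$ we have $x_j^q\in[H,H]$, so the kernel of $F\to H$ contains an element
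$$w_j\in x_j^q[F,F].$$

*Step 1: the matrix at level $q-1$.* Let
$$\Lambda=\mathbb F_p[t_1,\dots,t_n]/(t_1,\dots,t_n)^{q+1}.$$
Define $\phi:F\to\Lambda^\times$ by $\phi(x_i)=1+t_i$ for $i\le n$ and $\phi(x_i)=1$ for $i>n$. Let $\partial_i:F\to\Lambda$ be the Fox derivatives, that is, the cocycles with
$$\partial_i(uv)=\partial_i(u)+\phi(u)\partial_i(v),\qquad \partial_i(x_j)=\delta_{ij}.$$
For all $w\in F$,
$$\phi(w)-1=\sum_{i\le n}\partial_i(w)\,t_i,$$
because both sides are cocycles that agree on the generators.

Since $\Lambda$ is commutative of characteristic $p$, we have $\phi(w_j)=1+t_j^q$. For $i,j\le n$, let $B_{ji}(t)$ be the homogeneous part of degree $q-1$ of $\partial_i(w_j)$. Comparing terms of degree $q$ gives the polynomial identities
$$\sum_{i\le n}B_{ji}(t)\,t_i=t_j^q\qquad(1\le j\le n).$$
So Lemma 1 applies over $\overline{\mathbb F}_p$. It gives a finite extension $\mathbb F$ of $\mathbb F_p$ and a nonzero $\lambda\in\mathbb F^n$ with $\operatorname{rank}B(\lambda)\ge n/q$. Dimensions below are over $\mathbb F$.

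*Step 2: counting conditions.* Let $M=\mathbb F[s]/(s^q)$. Let $x_i$ act on $M$ by $1+\lambda_is$ for $i\le n$, and trivially for $i>n$. Since $(1+\lambda_is)^q=1$, the action factors through $A$.

(To see the connection with [L1], send $m\in M$ to the function on $A$ whose value at $a$ is the coefficient of $s^{q-1}$ in $m\prod_i(1+\lambda_is)^{a_i}$. Then $s^{q-1-\ell}$ becomes a polynomial function of level $\ell$.)

The values $f(x_i)$ of a cocycle $f\in Z^1(F,M)$ can be chosen freely, so $\dim Z^1(F,M)=qd$. Moreover,
$$f(w)=\sum_{i\le d}\partial_i(w)\big|_{t=\lambda s}\;f(x_i).$$
Define a linear map $T:Z^1(F,M)\to\mathbb F^n$ by letting $T(f)_j$ be the coefficient of $s^{q-1}$ in $f(w_j)$. It vanishes on $Z^1(H,M)$.

If $f(x_i)=v_i\in\mathbb F$ for $i\le n$ and $f(x_i)=0$ otherwise, then $T(f)=B(\lambda)v$. Thus $T$ has rank at least $n/q$, and
$$\dim Z^1(H,M)\le qd-\frac nq. \tag{2}$$

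*Step 3: passing to the whole cover.* Write $\mathbb F[A]=\mathbb F[t_1,\dots,t_n]/(t_1^q,\dots,t_n^q)$, with $t_i=x_i-1$. After renumbering, $\lambda_1\ne0$. Put
$$u_1=t_1/\lambda_1,\qquad u_i=t_i-\lambda_iu_1\quad(i\ge2).$$
Taking $q$-th powers is additive, so $\mathbb F[A]=\mathbb F[u_1,\dots,u_n]/(u_1^q,\dots,u_n^q)$.

Filter this module by the powers of the ideal $(u_2,\dots,u_n)$. The successive quotients are direct sums of copies of $\mathbb F[A]/(u_2,\dots,u_n)\cong M$. There is one copy for each nonzero monomial in $u_2,\dots,u_n$, so there are $q^{n-1}$ in all. The functor $Z^1(H,-)$ is left exact, so (2) gives
$$\dim Z^1(H,\mathbb F[A])\le q^{n-1}\Big(qd-\frac nq\Big)=|A|\Big(d-\frac n{q^2}\Big).$$

By Shapiro's lemma, $\dim H^1(H,\mathbb F[A])=d(N)$. The coboundaries have dimension $|A|-1$. Hence
$$d(N)+|A|-1\le|A|\Big(d-\frac n{q^2}\Big),$$
which is the claim. ∎

For a finitely generated abelian group or $\mathbb Z_p$-module $V$, put
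$$s_k(V)=\dim_{\mathbb F_p}p^kV/p^{k+1}V .$$
This is the free rank plus the number of $p$-primary cyclic summands of order greater than $p^k$. It cannot increase on passing to a quotient, and
$$s_k(V)\le\operatorname{rank}V+\frac{\log_p|V_{\rm tors}|}{k+1}. \tag{3}$$

**Proposition 3.** *Let $P$ be a finitely generated pro-$p$ group, and let $k,\ell\ge1$. There is a term $L$ of the derived $p$-series of $P$ such that every open subgroup $W\le D^{k\ell}P$ satisfies*
$$\frac{d(W)-1}{[P:W]}\le\frac{s_k(L^{ab})}{[P:L]}+\frac{2p^{2k}d(P)}{\ell}.$$

*Proof.* For open $U\le P$, put $g(U)=(d(U)-1)/[P:U]$. By Schreier's inequality, $g(V)\le g(U)$ whenever $V\le U$. In particular, $-1\le g\le d(P)-1$.

Let $n_a$ be the number of summands $\mathbb Z/p^a$ in $U^{ab}$. The image of $D^kU$ in $U^{ab}$ is $p^kU^{ab}$. So for $a\le k$, the kernel of a projection of $U$ onto the summand $(\mathbb Z/p^a)^{n_a}$ contains $D^kU$. Proposition 2 and monotonicity give
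$$\frac{n_a}{[P:U]}\le p^{2a}\big(g(U)-g(D^kU)\big).$$
Summing over $1\le a\le k$ yields
$$\frac{d(U)-s_k(U^{ab})}{[P:U]}\le 2p^{2k}\big(g(U)-g(D^kU)\big). \tag{4}$$

The $\ell$ differences $g(D^{jk}P)-g(D^{(j+1)k}P)$, for $0\le j<\ell$, sum to at most $d(P)$. Choose $j$ for which the difference is at most $d(P)/\ell$, and set $L=D^{jk}P$. Since $W\le L$, we have $g(W)\le d(L)/[P:L]$. Now apply (4) with $U=L$. ∎

Proposition 3 also applies to the derived $p$-series of a finitely generated discrete group $H$, with $d_p$ in place of $d$. Indeed, if $P$ is the pro-$p$ completion of $H$, then $D^mP$ is the pro-$p$ completion of $D^mH$. The two subgroups have the same index, and $(D^mP)^{ab}=(D^mH)^{ab}\otimes\mathbb Z_p$.

## 3. Summands of large order

The next lemma combines two standard tools: the determinant bound for torsion and Kazhdan's inequality, which is the elementary half of Lück's theorem.

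**Lemma 4.** *Let $G$ be finitely generated and let $\varepsilon>0$. There is $k\geq1$ with the following property. If $L_i$ are finite-index normal subgroups of $G$, and each $g\neq1$ lies in only finitely many $L_i$, then*
$$\limsup_i\frac{s_k(L_i^{ab})}{[G:L_i]}\le b_1^{(2)}(G)+\varepsilon .$$

*Proof.* Write $G=\langle x_1,\dots,x_e\mid r_1,r_2,\dots\rangle$, where the $r_j$ are nonempty words. The list may be finite. Let $Y_n$ be the presentation complex that uses only the first $n$ relators. Let $\Delta_n\in M_e(\mathbb ZG)$ be the Laplacian on 1-cochains of its cover with deck group $G$.

The kernel of $\Delta_n$ on $\ell^2(G)^e$ consists of the square-summable 1-cochains on the Cayley graph that are orthogonal to the coboundaries of $\ell^2$-functions and vanish on all translates of $r_1,\dots,r_n$. These kernels decrease with $n$. Their intersection is the space of harmonic $\ell^2$-cocycles, whose von Neumann dimension is $b_1^{(2)}(G)$. By continuity of dimension, we can fix $n$ with
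$$\dim_G\ker\Delta_n\le b_1^{(2)}(G)+\varepsilon/2 .$$
Put $c=\sum_{j\le n}\log_p|r_j|$, and choose $k$ with $c/(k+1)\le\varepsilon/2$.

Let $Z_i$ be the cover of $Y_n$ with deck group $G/L_i$. Then $H_1(Z_i;\mathbb Z)$ surjects onto $L_i^{ab}$.

The torsion subgroup of $H_1(Z_i;\mathbb Z)$ is that of the cokernel of the second cellular boundary matrix. Its order divides every nonzero minor of maximal size. Such a minor is bounded by the product of the $\ell^1$-norms of its columns, and a column coming from $r_j$ has norm at most $|r_j|$. Therefore
$$\log_p|H_1(Z_i;\mathbb Z)_{\rm tors}|\le c\,[G:L_i].$$
By (3),
$$\frac{s_k(L_i^{ab})}{[G:L_i]}\le\frac{b_1(Z_i;\mathbb Q)}{[G:L_i]}+\frac\varepsilon2 .$$

Let $\nu_i$ be the eigenvalue counting measure of $\Delta_n$ on $\mathbb C[G/L_i]^e$, divided by $[G:L_i]$. Let $\nu$ be the spectral measure of $\Delta_n$ for the von Neumann trace. All these measures are supported in one bounded interval. By the hypothesis on $(L_i)$, each moment of $\nu_i$ eventually equals the corresponding moment of $\nu$. Hence $\nu_i\to\nu$ weakly. Since $\{0\}$ is closed,
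$$\limsup_i\frac{b_1(Z_i;\mathbb Q)}{[G:L_i]}=\limsup_i\nu_i(\{0\})\le\nu(\{0\})=\dim_G\ker\Delta_n .$$
The lemma follows. ∎

## 4. Proofs of the group-theoretic results

**Proof of Theorem B.** Suppose $G$ has $e$ generators. Fix $\varepsilon>0$ and take $k$ from Lemma 4. Then choose $\ell$ with $2p^{2k}e/\ell\le\varepsilon$.

Apply Proposition 3 to each $G_i$, obtaining a term $L_i$ of its derived $p$-series. The subgroup $L_i$ is characteristic in $G_i$, hence normal in $G$. Since $L_i\le G_i$, the sequence $(L_i)$ satisfies the hypothesis of Lemma 4.

Schreier's inequality gives $d_p(G_i)\le e[G:G_i]$. Once $m_i\ge k\ell$, dividing the inequality of Proposition 3 by $[G:G_i]$ gives
$$\frac{d_p(N_i)-1}{[G:N_i]}\le\frac{s_k(L_i^{ab})}{[G:L_i]}+\varepsilon .$$
As $[G:N_i]\to\infty$, Lemma 4 yields
$$\limsup_i\frac{d_p(N_i)}{[G:N_i]}\le b_1^{(2)}(G)+2\varepsilon.$$
Since $\varepsilon$ was arbitrary, the upper bound follows.

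For the lower bound, note that $(N_i)$ is a residual chain. If $G$ is finitely presented, use $d_p(N_i)\ge b_1(N_i;\mathbb Q)$ and Lück's theorem. If $G$ is residually-$p$, so is each $N_i$, and (1) gives
$$d_p(N_i)\ge b_1^{(2)}(N_i)=[G:N_i]\,b_1^{(2)}(G).$$
In both cases the limit is $b_1^{(2)}(G)$. ∎

**Proof of Theorem A.** Apply Theorem B with $G_i=D^iG$ and $m_i=i$. The subgroups $N_i=D^{2i}G$ form a cofinal $p$-chain, so the limit in Theorem B is $RG_p(G)$. ∎

**Proof of Corollary C.** If one group is finite, so is the other, and both numbers vanish. Assume both are infinite. Part 1 follows from Theorem A, because $RG_p$ depends only on the pro-$p$ completion.

For part 2, it suffices by symmetry to show that $b_1^{(2)}(G)\le b_1^{(2)}(H)$. Passing to corresponding finite-index subgroups multiplies both numbers by the same index. We may therefore assume that $G$ is residually-$p$.

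Take a descending base of open normal subgroups in the common profinite completion. It cuts out residual chains $(G_i)$ and $(H_i)$, and $G_i$ and $H_i$ have isomorphic profinite completions. Hence $D^iG_i$ and $D^iH_i$ have the same index and the same $d_p$. By Theorem B, their common normalized value of $d_p$ tends to $b_1^{(2)}(G)$ and has upper limit at most $b_1^{(2)}(H)$.

Finally, a finitely generated linear group is virtually residually-$p$ for some $p$, by Platonov's theorem. ∎

**Proof of Corollary D.** Let $\tau_j$ be the $p$-rank of the torsion subgroup of $H_j(X_i;\mathbb Z)$. The universal coefficient theorem gives
$$b_j(X_i;\mathbb F_p)-b_j(X_i;\mathbb Q)=\tau_j+\tau_{j-1}.$$
By Theorem A or B together with Lück's theorem, $\tau_1=o(\deg(X_i\to X))$. For a 2-complex, all other $\tau_j$ vanish. For a closed orientable manifold of dimension $m\le4$, duality gives $\tau_j=\tau_{m-j-1}$, so each $\tau_j$ is $0$ or $\tau_1$. Now apply Lück's theorem in degree $j$. ∎

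## 5. Proof of Theorem E

**Parts 1 and 2.** Let $P$ be the Galois group of a pro-$p$ extension of $K$ whose ramified finite primes lie in a finite set $S$, none of them above $p$. Put $Q=\prod_{v\in S}Nv$.

We first recall the standard bound on abelianizations. Let $U\le P$ be open, with fixed field $L$. Since $L/K$ is tamely ramified,
$$|\operatorname{disc}L|\le\big(Q\,|\operatorname{disc}K|\big)^{[L:K]}.$$
By Minkowski's theorem, every ideal class of $L$ contains an integral ideal of norm at most $|\operatorname{disc}L|^{1/2}$. Hence
$$h_L\le|\operatorname{disc}L|\;\zeta_L(2)\le 2^{[L:\mathbb Q]}|\operatorname{disc}L| .$$

By class field theory and tameness, $U^{ab}$ is a quotient of the narrow ray class group modulo the product of the primes of $L$ above $S$. Thus $|U^{ab}|\le 2^{[L:\mathbb Q]}Q^{[L:K]}h_L$. Altogether,
$$\log_p|U^{ab}|\le c\,[P:U],$$
with $c$ independent of $U$. In particular, $P$ is finitely generated.

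By (3) and Proposition 3, every open $W\le D^{k\ell}P$ satisfies
$$\frac{d(W)-1}{[P:W]}\le\frac c{k+1}+\frac{2p^{2k}d(P)}\ell .$$
For large $n$, take $k=\lfloor\frac14\log_pn\rfloor$ and $\ell=\lfloor n/k\rfloor$. Then $k\ell\le n$ and $p^{2k}\le\sqrt n$. Enlarging the constant to cover small $n$, we obtain
$$\frac{d(W)-1}{[P:W]}\le\frac C{\log n}\qquad\text{for all open }W\le D^nP,\ n\ge2. \tag{5}$$
If $P$ is infinite, the left side is nonnegative. This proves part 2.

For part 1, let $P$ be the Galois group of the maximal unramified pro-$p$ extension. The field $K_n$ is the fixed field of the $n$-th derived subgroup $P^{(n)}$, which is open and lies in $D^nP$. Also $d(P^{(n)})=\operatorname{rk}_p\mathrm{Cl}(K_n)$. Apply (5).

**Part 3.** Let $P$ be the Galois group in question. Let $U\le P$ be open, with fixed field $L$, and let $S_L$ be the set of primes of $L$ above $S$. Kummer theory and the $S$-unit theorem give
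$$d(U)=\tfrac12[L:\mathbb Q]+|S_L|+\operatorname{rk}_p\mathrm{Cl}_S(L), \tag{6}$$
where the $S$-class group $\mathrm{Cl}_S(L)$ is a quotient of $\mathrm{Cl}(L)$. As $|S_L|\ge1$, this shows that $RG(P)\ge[K:\mathbb Q]/2$.

Fix $\varepsilon>0$. Every finite prime is finitely decomposed in the cyclotomic $\mathbb Z_p$-extension of $K$, so some layer $L$ has $|S_L|\le\varepsilon[L:K]$. The fields $L_n$ of the Hilbert $p$-class field tower of $L$ correspond to open subgroups of $P$, and they satisfy $|S_{L_n}|\le\varepsilon[L_n:K]$. By (6) and part 1 applied to $L$,
$$RG(P)\le\frac{[K:\mathbb Q]}2+\varepsilon+\frac{C(L,p)}{\log n}.$$
Let $n\to\infty$, and then let $\varepsilon\to0$. ∎
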